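# Fluctuations of a hard-sphere gas on the whole lifespan of the Boltzmann solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hard spheres on the torus, in any dimension $d\ge2$, in the Boltzmann–Grad limit and out of equilibrium. We prove that the fluctuation field converges, as a process, to the solution of the fluctuating Boltzmann equation on every time interval on which the Boltzmann solution keeps a Gaussian bound. On the same interval, cumulants of all orders have their optimal size in the number of particles, and the Gaussian approximation remains valid far in the tails.

## 1 Introduction

A dilute gas follows the Boltzmann equation on average. Its small fluctuations are expected to be Gaussian, with a noise produced by the collisions [9, 21]. Bodineau, Gallagher, Saint-Raymond and Simonella [2, 3] derived this picture from Newton's laws, away from equilibrium, for a fraction of the mean free time. In this paper we remove the restriction on time from their central limit theorem.

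We consider $\mathcal N$ spheres of diameter $\varepsilon$ on $\mathbb T^d$, with a grand canonical initial distribution of activity $\mu f^0$, where $\mu=\varepsilon^{-(d-1)}$. The empirical density and the fluctuation field are
$$\pi^\varepsilon_t=\frac1\mu\sum_{i=1}^{\mathcal N}\delta_{\mathbf z_i(t)},\qquad \zeta^\varepsilon_t=\sqrt\mu\,\big(\pi^\varepsilon_t-\mathbb E_\varepsilon\pi^\varepsilon_t\big).$$
Let $[0,T]$ be any interval on which the Boltzmann solution $f$ with datum $f^0$ is bounded by a Gaussian (hypothesis (H) below). We prove the following properties.

1. *Central limit theorem* (Theorem 2). The process $\zeta^\varepsilon$ converges in law, in the Skorokhod space over $[0,T]$, to the Gaussian solution of
$$d\zeta_t=\mathcal L_t\zeta_t\,dt+d\eta_t, \tag{1.1}$$
where $\mathcal L_t$ is the Boltzmann operator linearized at $f_t$. The covariance converges at a polynomial rate in $\varepsilon$.

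2. *Cumulants* (Theorem 1). For every $p\ge2$, the cumulants of order $p$ of $\zeta^\varepsilon$ are bounded by $C^p(p!)^\gamma\mu^{1-p/2}$. The power of $\mu$ is that of independent particles.

3. *Moderate deviations* (Theorem 3). The tails of $\zeta^\varepsilon$ are Gaussian, with a vanishing relative error, up to $\varepsilon^{-c}$ standard deviations.

For short times, the law of large numbers is due to Lanford [12], the covariance to Spohn [20], and the convergence of the process to [2, 3]. At equilibrium, the central limit theorem was extended to all times in [4]. Deng, Hani and Ma [6, 7] proved the law of large numbers on the whole regular lifespan (see also [11]). The closest result to ours is the recent preprint [14], which obtains Gaussian finite-dimensional limits on that lifespan for the gas in $\mathbb R^3$. We work on the torus, as in [2], and add convergence of the process, all dimensions, rates, and control of all orders.

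Our main restriction is the exponent $\gamma$, which is large and depends on $T$. For short times one has $\gamma=1$ [3], which gives access to large deviations. We do not reach this value, and the large deviation theorem of [2] is not extended here.

Several ingredients come from earlier work. The division of time into layers, with a recentering in each layer, is the scheme of [6]. The centered functions are the correlation errors of [15], and the estimate of clusters by relative translations follows [3]. Our bound on the momentum exchanged in collisions is in the spirit of [18]. The estimate of large histories and the control of remainders are proved directly on Lanford's collision trees, and no estimate of [6, 7, 14] is used.

Section 2 describes the strategy and Section 3 sets up the collision trees. Section 4 proves the cumulant bounds. Sections 5 and 6 treat the fluctuating Boltzmann equation and the moderate deviations.

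## 2 Strategy

We cut $[0,T]$ into $K$ layers, on each of which Lanford's expansion converges. At the bottom of a layer, we split the correlation functions into a product and centered parts, and expand only the centered parts further. This produces *histories*, which are collision trees spanning several layers. A branch can stop only if it touches another branch, since otherwise it cancels against the centering.

A history with $J$ stopping branches has weight $C^J$, with $C$ large when $T$ is large. The main step, Proposition 1, shows that the $J$ contacts cost more than any exponential of $J$. Most trees have many *cherries*, that is, creations whose two branches do not split again. The parameters of a cherry move its branches rigidly and affect nothing else until their first contact. This gives an independent small factor for each cherry, however many recollisions occur elsewhere.

A cumulant of order $p$ is then a sum over histories whose families are linked by contacts. Each link costs $1/\mu$, which gives Theorem 1. For $p=2$, only histories with at most one contact survive, and they sum to the covariance of (1.1).

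## 3 Collision trees

### 3.1 Hard-sphere model

Let $\mathbb D=\mathbb T^d\times\mathbb R^d$. The spheres move freely between collisions. At a collision with normal $\omega$, the velocities $v,v_*$ become
$$v'=v+((v_*-v)\cdot\omega)\,\omega,\qquad v_*'=v_*-((v_*-v)\cdot\omega)\,\omega .$$
The flow is defined almost everywhere [1]. The initial measure $\mathbb P_\varepsilon$ has density
$$\frac1{\mathcal Z}\frac{\mu^N}{N!}\,\mathbf 1_{\mathcal D_N}(Z_N)\prod_{i=1}^Nf^0(z_i),$$
where $\mathcal D_N$ is the set of configurations without overlap. In particular $\mathcal N\le C\varepsilon^{-d}$. The Boltzmann equation reads
$$\partial_tf+v\cdot\nabla_xf=\int(f'f'_*-ff_*)\,((v-v_*)\cdot\omega)_+\,d\omega\,dv_* .\tag{3.1}$$
We write $\|g\|_\lambda=\sup|g|e^{\lambda|v|^2}$ and assume throughout:

**(H)** *The probability density $f^0$ satisfies $\|f^0\|_{\beta_0}+\|\nabla_xf^0\|_{\beta_0}\le C_0$ for some $\beta_0>0$, and (3.1) has a mild solution $f\ge0$ on $[0,T]$ with datum $f^0$ and $\sup_t\|f_t\|_{\beta_0}\le C_0$.*

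Constants $C,c>0$ depend on $d,T,C_0,\beta_0$ and, once it is fixed, on $K$. The diameter $\varepsilon$ is always small enough.

Set $\beta=\beta_0/4$. For $\beta\le\lambda'<\lambda\le\beta_0$, the collision part of $\mathcal L_t$ maps $\|\cdot\|_\lambda$ to $\|\cdot\|_{\lambda'}$ with norm $C(\lambda-\lambda')^{-1/2}$. The $m$-th Duhamel iterate is thus $O(C^mm^{m/2}/m!)$, and the propagator $U(t,s)$ of $\mathcal L$ exists on all of $[0,T]$. Likewise, for $0\le\lambda<\lambda'\le\beta$, the adjoint $U^*(t,s)$ maps functions bounded by $e^{\lambda|v|^2}$ to functions bounded by a multiple of $e^{\lambda'|v|^2}$. Applied to the linear equation for $f(t,x+y,v)-f(t,x,v)$, the same iteration gives
$$\|f_t\|_{2\beta}+\|\nabla_xf_t\|_{2\beta}\le A\qquad(t\le T).\tag{3.2}$$

### 3.2 Pseudo-trajectories

Let $W$ be a bounded symmetric function of the configuration. The correlation functions of the signed measure $W\mathbb P_\varepsilon$ are defined by
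$$\mathbb E_\varepsilon\Big[W\sum_{i_1,\dots,i_n\text{ distinct}}h_n(\mathbf z_{i_1}(t),\dots,\mathbf z_{i_n}(t))\Big]=\mu^n\int_{\mathbb D^n}F_n(t)h_n,\qquad F_0=\mathbb E_\varepsilon W .$$

A *pseudo-trajectory* starts from $n$ *roots* at time $t$ and follows the hard-sphere flow backward to time $s$. It has $m$ *creations* $(a_j,t_j,\omega_j,v_j)$, with $t>t_1>\dots>t_m>s$. At time $t_j$, a fresh particle $j$ with velocity $v_j$ is added at $x_{a_j}+\varepsilon\omega_j$, where the *parent* $a_j$ is an existing particle. Put
$$b_j=(v_j-v_{a_j}(t_j^+))\cdot\omega_j .$$
If $b_j>0$, the pair scatters at once. The pseudo-trajectory is *admissible* if no overlap occurs. A root with its descendants is a *tree*, and the particles at time $s$ are the *leaves*. From now on, "before" and "after" refer to the order of construction, that is, to decreasing time.

If $\Psi$ denotes the configuration of the leaves, then almost everywhere
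$$F_n(t,Z_n)=\sum_m\sum_{(a_j)}\int\mathbf 1_{\rm adm}\,F_{n+m}(s,\Psi)\prod_{j=1}^mb_j\,dt_j\,d\omega_j\,dv_j .\tag{3.3}$$
This is Lanford's series. It holds for measurable densities with a Gaussian bound [19], and the sum is finite because $\mathcal N$ is bounded. We use three of its properties.

- **(F1)** The measure on the parameters is a product over the $n$ trees.
- **(F2)** For fixed parents, the map from the roots and the parameters to $\Psi$ has Jacobian $\mu^{-m}\prod|b_j|$.
- **(F3)** If $N=n+m$ and $N\varepsilon$ is small, this map has multiplicity at most $e^{CN^4}(1+|V_N|^2)^N$, where $V_N$ lists the velocities of the leaves.

For (F3), recall that $N$ equal balls in $\mathbb R^d$ collide at most $(32N^{3/2})^{N^2}$ times [5]. On the torus, this applies during time intervals of length $c/(N|V_N|)$, on which the balls split into independent groups of small diameter. A preimage is determined by the signs of the $b_j$ and by the collisions of the forward flow at which the fresh particles disappear.

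For $W=1$, the Mayer expansion [16] gives
$$F_n(0,Z_n)=\mathbf 1_{\mathcal D_n}(Z_n)\prod_if^0(z_i)\,\exp\big(-\nu\{\text{clusters meeting some }x_i\}\big).\tag{3.4}$$
Here a *cluster* is a finite set of points connected by steps of length at most $\varepsilon$, and it *meets* $x$ if it has a point within distance $\varepsilon$ of $x$. The signed measure $\nu$ gives total variation at most $(C\varepsilon)^k$ to the clusters of $k$ points meeting a given $x$.

### 3.3 Geometric estimates

**Lemma 1.** *Let $V\ge1$.*

*(a) Let $\rho\le\tau$, and let $x$ be a $4V$-Lipschitz path in $\mathbb T^d$, defined on a subinterval of $[\tau,T]$. The set of $|\xi|\le2V$ such that $|x(\sigma)-\sigma\xi|\le\rho$ for some $\sigma$ has volume at most $CV^{d+1}(\rho/\tau)^{d-1}$.*

*(b) Let $\xi$ be one of the four vectors*
$$u,\qquad(u\cdot\omega)\omega,\qquad u-(u\cdot\omega)\omega,\qquad u-2(u\cdot\omega)\omega .\tag{3.5}$$
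*For any Borel set $B$, the set of $(\omega,u)$ with $|u|\le2V$ and $\xi\in B$ has measure at most $CV^{d-1}|B|^{1/d}$.*

*(c) Consider $n$ particles with speeds at most $V$, with $n\varepsilon$ small. Suppose that some pairs collide as hard spheres and the others cross freely. The sum of the normal relative speeds over all collisions during a time $T$ is at most $Cn^2V^2$.*

*Proof.* (a) Cut the interval into pieces of length $\rho/V$. On the piece starting at $\sigma$, the vector $\xi$ lies in one of $O(V^d)$ balls of radius $C\rho/\sigma$, one for each period. Summing their volumes gives the bound.

(b) Write $u=\lambda\omega+u^\perp$. The image of $d\omega\,d\lambda$ under $\xi=\lambda\omega$ is $2|\xi|^{1-d}d\xi$. The image of $d\omega\,du^\perp$ under $\xi=u^\perp$ is $C|\xi|^{-1}d\xi$. In all four cases, $\xi$ therefore has density at most $CV^{d-1}|\xi|^{1-d}$.

(c) Let $\chi$ be an even function on $\mathbb T^d$, equal to $(\varepsilon^2+|x|^2)^{1/2}$ for $|x|\le1/4$, with $|\nabla\chi|\le C$ and $D^2\chi\ge-C$. Then $G=\sum_{i<l}\chi(x_i-x_l)$ satisfies $|\dot G|\le Cn^2V$, and $\ddot G\ge-Cn^2V^2$ between collisions. At a collision with $x_1-x_2=\varepsilon\omega$ and normal speed $b>0$, the derivative $\dot G$ jumps by
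$$b\,\omega\cdot\Big(2\nabla\chi(\varepsilon\omega)+\sum_{l>2}\big[\nabla\chi(x_1-x_l)-\nabla\chi(x_2-x_l)\big]\Big)\ge b(\sqrt2-Cn\varepsilon)\ge b .$$
Integrating in time concludes the proof. ∎

## 4 Dynamical correlations

We denote joint cumulants by $\kappa_p$.

**Theorem 1 (Cumulant bounds).** *Assume (H) and fix $n_0\ge1$. There are $C,\gamma,\varepsilon_0>0$ such that, for all $\varepsilon\le\varepsilon_0$, all $p\ge2$, all times $s_1,\dots,s_p\in[0,T]$ taking at most $n_0$ distinct values, and all bounded measurable $h_1,\dots,h_p$,*
$$\big|\kappa_p\big(\zeta^\varepsilon_{s_1}(h_1),\dots,\zeta^\varepsilon_{s_p}(h_p)\big)\big|\le C^p(p!)^\gamma\,\mu^{1-p/2}\prod_i\|h_i\|_\infty .$$

We may assume $|h_i|\le1$ and $s_1\ge\dots\ge s_p$.

### 4.1 Layers and histories

Choose $0=\theta_0<\dots<\theta_K=T$, with steps at most $2T/K$, so that every $s_i$ is some $\theta_k$. The large integer $K\ge2n_0$ is fixed in Lemma 2. Put $\ell=p|\log\varepsilon|$ and define, downward in $k$,
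$$N_K=p,\qquad M_k=\ell^2N_{k+1},\qquad L_k=M_k^{12},\qquad N_k=3L_kN_{k+1}.$$
These numbers are at most $\ell^C$. Until the end of Section 4.6, we assume $p\le\varepsilon^{-a_0}$, with $a_0$ so small that $N_0\le\varepsilon^{-a}$ for the exponent $a$ of Proposition 1.

Let $g_0=F_1(0)$ for $W=1$. Define $g_{k+1}$ as the right side of (3.3) for one root on $[\theta_k,\theta_{k+1}]$, restricted to $m\le M_k$, with $g_k^{\otimes(m+1)}$ in place of $F_{m+1}$. At time $\theta_k$, define centered functions $E_n$ by the equivalent formulas
$$E_n=\sum_{R\subset\{1,\dots,n\}}(-1)^{n-|R|}F_{|R|}(Z_R)\prod_{i\notin R}g_k(z_i),\qquad F_n=\sum_{S\subset\{1,\dots,n\}}E_{|S|}(Z_S)\prod_{i\notin S}g_k(z_i).\tag{4.1}$$
If $s_i=\theta_k$, the $i$-th *observation* is
$$Y_i=\sum_lh_i(\mathbf z_l(s_i))-\mu\int g_kh_i .$$
It differs from $\sqrt\mu\,\zeta^\varepsilon_{s_i}(h_i)$ by a constant, and $|Y_i|\le C\varepsilon^{-d}$. We compute $\mathbb E_\varepsilon\prod_{i\in I}Y_i$, which is $E_0$ for $W=\prod_{i\in I}Y_i$, by three rules.

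**Observation rule.** If $Y_i$ is observed at time $\theta_k$, then at that time
$$E_n^{WY_i}(Z_n)=\mu\int h_i(z)E^W_{n+1}(Z_n,z)\,dz+\sum_{l\le n}h_i(z_l)\Big(E^W_n(Z_n)+g_k(z_l)E^W_{n-1}(Z_n\setminus z_l)\Big).\tag{4.2}$$
Indeed, the generating functional of the $\mu^nE_n$ is $\mathbb E_\varepsilon[W\prod_l(1+\phi(\mathbf z_l))]e^{-\mu\int g_k\phi}$, and (4.2) follows by differentiating it in the direction $h_i(1+\phi)$. Thus an observation either introduces a new root, called a *top particle*, or multiplies an existing root by $h_i$, or deletes an existing root.

**Layer rule.** In the first formula of (4.1) at time $\theta_{k+1}$, expand $F_{|R|}$ by (3.3). Keep the terms in which every tree has at most $M_k$ creations, and call the rest the *remainder*. Expand each $g_{k+1}$ by its definition, and expand $F(\theta_k)$ by the second formula of (4.1).

Each root now carries a tree. The trees of $R$ are *real* and interact with each other. Every other tree is a *ghost*: it evolves alone and carries a sign $-1$. A set $S$ of leaves of real trees is *marked* and evaluated by $E_{|S|}(\theta_k)$. The other leaves are evaluated by $g_k$.

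Two trees *touch* if two of their particles come within distance $\varepsilon$ during the layer. Call a tree *idle* if it has no marked leaf and touches no other tree. Switching the first idle tree between real and ghost changes neither the trajectories nor the set of idle trees, and it reverses the sign. By (F1), all terms with an idle tree cancel.

**Initial rule.** At time $0$, once all observations have been treated, $W=1$. Expand the exponential in (3.4) and share each cluster equally among the roots it meets. Each root then carries a *static tree*, which is a collection of clusters meeting it. For $n=1$, this is an expansion of $g_0$. Two static trees touch if they contain points, roots included, within distance $\varepsilon$. The same switch cancels the terms in which some static tree touches no other. If the clusters have $\bar m$ points in total, their total weight is at most $2^n(C\varepsilon)^{\bar m}$, and roots whose trees touch are within distance $(\bar m+1)\varepsilon$.

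We apply these rules from time $T$ down to $0$. Marked leaves become the roots of the next layer, and the other leaves are deleted. A resulting term is a **history**. It has $q\le p$ top particles, each with a *family* of descendants, and $m$ creations, numbered by decreasing time. A root is *terminal* if its tree has no marked leaf, if an observation deletes it, or if it carries a static tree. Let $J\le m+q$ be the number of terminal roots. There are at most $J$ roots at any time, and every terminal root not deleted by an observation touches another tree.

The estimates below also cover two extensions of this notion:

- superpositions of histories from independent *replicas* of the gas, which do not interact, with at most $p$ observations in total;
- histories with *exceptional layers*, in which idle trees are allowed, trees have up to $2L_k$ creations, and at least one tree has more than $M_k$.

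In all cases, at most $N_k$ particles appear down to time $\theta_k$.

Two particles are *in contact* if their distance is at most $\varepsilon$, except at the instant when one is created from the other. At time $0$, the threshold is $(\bar m+1)\varepsilon$. A history is *connected* if contacts link all its families.

### 4.2 The mass of a set of histories

Let $Z^*$ be the states of the top particles, and put $\mathcal E=\sum|v_i^*|^2+\sum|v_j|^2$. Let $\mathsf D$ denote the discrete data: the labels that are real or marked in each layer, and the replica and action of each observation. Define the *mass* of a set $\mathcal H$ of histories by
$$\mathbf M(\mathcal H)=\sum_{\mathsf D,\bar m,(a_j)}\int_{\mathcal H}(2A)^{m+q}\,2^J(C\varepsilon)^{\bar m}e^{-\beta\mathcal E}\,dZ^*\prod_j|b_j|\,dt_j\,d\omega_j\,dv_j .$$
Each particle ends in exactly one factor $g_k$ or $f^0$, and Lemma 4 will give $\|g_k\|_\beta\le2A$. By conservation of energy, histories with $q$ top particles therefore contribute at most $\mu^q$ times their mass.

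For fixed $m,q,\bar m,\mathsf D$, let $\mathbf P$ be the following product probability. Top positions and normals are uniform, and velocities have density proportional to $e^{-\beta|v|^2}$. Times are uniform on the simplex in $[0,T]$, and $a_j$ is uniform among the $q+j-1$ earlier labels. Parameters that do not describe an admissible history have weight zero.

We write $\Gamma$ for any quantity bounded by $(m+2p)^{Cp}$. We put $w=\mu^{1-q}$ when only connected histories are considered, and $w=1$ otherwise.

**Lemma 2.** *For $K$ large enough, the following holds.*

*(i) Histories with $m$ creations and $J$ terminal roots have mass at most $w\,\Gamma\,C^J4^{-m}$. This remains true with an extra factor $e^{\beta\mathcal E/4}\varepsilon^{-\bar m/2}$ in the integrand. With $w=1$, it also holds for fixed top positions.*

*(ii) For any set $\mathcal H$ of histories with $m$ creations,*
$$\mathbf M(\mathcal H)\le w\,\Gamma\,C^m\sup_{\mathsf D,\bar m}\big(\mathbf P(\mathcal H)/w\big)^{1/2}.$$

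*Proof.* (i) Fix the numbers $m_k$ of creations in the layers. A layer has at most $N=J+m_k$ particles, so its statuses and marks can be chosen in $4^N$ ways. The data of the observations can be chosen in $\Gamma$ ways. We sum over the parents, starting with the last one, using
$$\sum_{a_j}|b_j|\le(\sqrt{N\mathcal E}+N)(1+|v_j|),\qquad(\sqrt{N\mathcal E}+N)^{m_k}e^{-\beta\mathcal E/8K}\le(C_*\sqrt K\,N)^{m_k}.$$
The times give $(2T/K)^{m_k}/m_k!$, and $N^{m_k}/m_k!\le e^N$. The layer thus contributes $C_*^J(C_*T/\sqrt K)^{m_k}$, with $C_*$ independent of $K$. We fix $K$ so that $C_*T/\sqrt K\le1/8$. Summing over the $m_k$ gives the bound with $w=1$.

For connected histories, call *group* a set of families linked by the contacts that have occurred so far. Groups merge $q-1$ times. Fix, in $\Gamma$ ways, which groups merge and the position of each merge among the creations. Replace the top positions by a global translation and the relative translations $y_1,\dots,y_{q-1}$ of the merging groups.

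Groups evolve independently before they merge. Hence velocities and relative positions inside groups do not depend on $y_i$ before the $i$-th merge. Given the earlier variables, $y_i$ lies in a union of tubes around relative trajectories, of volume at most
$$C(m+p)^2(\bar m+1)^d(1+\sqrt{\mathcal E})\,\varepsilon^{d-1}.\tag{4.3}$$
We sum over the parents and integrate over the $y_i$ in reverse order of appearance. The powers of $\mathcal E$ and $\bar m$ are absorbed at a cost $\Gamma$, and the factor $\mu^{1-q}$ remains.

(ii) There are at most $\Gamma C^m$ choices of $\mathsf D$. For each of them, the integral is at most $C^{m+p}\,\mathbf E[\mathbf 1_{\mathcal H}\prod|b_j|]$. The average of $b_j^2$ over $a_j$ is at most $2|v_j|^2+2\mathcal E/j$, and
$$\prod_j\big(2|v_j|^2+2\mathcal E/j\big)\le(2e\mathcal E)^m/m!\le C^me^{\beta\mathcal E/4}.$$
Integrating translations as above, the expectation of $\prod b_j^2$ over the histories considered is at most $w\Gamma C^m(\bar m+1)^{dp}$. The Cauchy–Schwarz inequality concludes the proof. ∎

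### 4.3 Recollisions in small histories

Let $p\le2$. A history with $\bar m=0$ is *simple* in two cases. Either $q=1$ and it has no contact, or $q=2$ and its only contact is a single collision or crossing between the two families, strictly inside a layer.

**Lemma 3.** *For $m\le|\log\varepsilon|$, the connected histories that are not simple have mass at most $wC^m\varepsilon^c$. Suppose instead that one contact between the families is parametrized by its time and normal, and that all other contacts are ignored. Then the parameters that do not describe a simple history satisfy the same bound.*

*Proof.* Write $\lesssim$ for inequalities up to $C^m$ and powers of $V=|\log\varepsilon|$. By Lemma 2(i), we may assume $\bar m=0$ and $\mathcal E\le V^2$. By Lemma 2(ii), it suffices to estimate $\mathbf P$.

If $q=2$, a merge at the instant when a particle appears confines the relative translation $y$ to a volume $\lesssim\varepsilon^d$. Any other merge is described by two particles with relative velocity $u$, a time $t$ and a normal $\omega$, with
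$$dy=\varepsilon^{d-1}|u\cdot\omega|\,dt\,d\omega .\tag{4.4}$$

Call *events* the creations and the merge. At an event, the relative velocity of a pair in the resulting group is *new* if it has just changed, or if the pair did not previously exist inside a group. Set $\rho=\varepsilon^{1/2}$ and $\tau=\rho/4V$. An event is *regular* if:

- **(R1)** its time is at distance at least $\rho$ from all $\theta_k$, and all pairs of the group other than its own are at distance at least $\rho$;
- **(R2)** new relative velocities are at distance at least $\varepsilon^{1/4}$ from $0$ and from the relative velocities inside the other group, if there is one;
- **(R3)** pairs with a new relative velocity, continued freely, have no contact at time lags between $\tau$ and $T$. For the merge, the two families also had no contact more than $\tau$ before it.

If all events are regular, the history is simple. Consider the first irregular event.

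Suppose it is a creation. By (R2) for the earlier events, (R1) fails only on a set of times of measure $\lesssim\rho\varepsilon^{-1/4}$. Each new relative velocity is, up to sign and a constant, one of the vectors (3.5), with $u=v_j-v_{a_j}$. Moreover $v_j$ has a bounded density given the earlier parameters. Lemma 1(a,b) then shows that (R2) or (R3) fails with conditional probability $\lesssim\varepsilon^{1/4}+(\varepsilon/\tau)^{(d-1)/d}$. If $q=2$, the merge supplies a further factor $\lesssim\varepsilon^{d-1}$ by (4.3).

Suppose it is the merge, between particles $i$ and $i'$. Another pair $l,l'$ from the two families has relative position $(x_l-x_i)-(x_{l'}-x_{i'})+O(\varepsilon)$. By (R2) for the earlier events, this vector moves with speed at least $\varepsilon^{1/4}$ as $t$ varies. So (R1) again fails on a set of times of measure $\lesssim\rho\varepsilon^{-1/4}$.

For (R2) and (R3), apply a Galilean boost to the second family. This leaves its internal structure and the regularity of the earlier events unchanged. Conditionally on everything else, the boost is Gaussian with density at most $C(m+1)^{d/2}$. Hence $u$ has a density $\lesssim1$, and Lemma 1(a,b) applies as for a creation. The factor $\varepsilon^{d-1}$ comes from (4.4).

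These estimates only involve the history up to the first irregular event, so they prove both statements. ∎

**Lemma 4.** *With $\beta_k=(2-k/K)\beta$, one has $\|g_k-f(\theta_k)\|_{\beta_k}\le\varepsilon^c$. In particular $\|g_k\|_\beta\le2A$.*

*Proof.* For $k=0$, this follows from (3.4). Assume it for $k$. For one root with fixed state $(x^*,v^*)$,
$$e^{-\beta_k\mathcal E}\le e^{-\beta_{k+1}|v^*|^2}\,e^{-\beta\mathcal E/K}\prod_je^{-\beta|v_j|^2}.$$
With the last two factors as weight, the proofs of Lemmas 2 and 3 apply to a single layer, uniformly in $(x^*,v^*)$. The series for $g_{k+1}$ thus converges geometrically in $\|\cdot\|_{\beta_{k+1}}$, and replacing $g_k$ by $f(\theta_k)$ changes it by $O(\varepsilon^c)$.

Iterating Duhamel's formula shows that $f(\theta_{k+1})$ is given by the same series with $\varepsilon=0$ and no recollisions. In both series, terms with $m\ge\delta|\log\varepsilon|$ contribute a positive power of $\varepsilon$. For $\delta$ small, so do the remaining parameters that produce a contact, by Lemma 3 and because Lemma 2(ii) applies to both integrands. For all other parameters, the two pseudo-trajectories have the same velocities and their positions differ by at most $m\varepsilon$. We conclude by (3.2). ∎

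### 4.4 Large histories

**Proposition 1.** *For all $\alpha,\Lambda>0$, there are $C_1,a>0$ with the following property. If $C_1p\log(2p)\le m\le\varepsilon^{-a}$, then histories with $m$ creations and at least $\alpha m$ terminal roots have mass at most $we^{-\Lambda m}$.*

*Proof.* We choose small constants $\delta_1\gg\delta_2$, then $a$ small and $C_1$ large. In particular $\Gamma\le e^m$. By Lemma 2(i), we may assume $\bar m\le m$ and $\mathcal E\le m^2$, so all speeds are at most $m$.

We cover the remaining histories by a few sets. By Lemma 2(ii), it suffices that each set satisfy either $\mathbf P\le we^{-\Lambda'm}$, with $\Lambda'$ as large as we wish, or
$$\mathbf M\le m^{Cm}\varepsilon^{c\delta_2m}.\tag{4.5}$$
Indeed, the right side of (4.5) is less than $\mu^{-p}e^{-2\Lambda m}$ when $C_1p\le m\le\varepsilon^{-a}$.

**Step 1: there are many cherries.** A creation $j$ has two *sides*. One is the fresh particle with its descendants. The other is the parent after $t_j$, with the descendants it acquires after $t_j$. The creation is *branching* if both sides contain a terminal root, and it is a *cherry* if each side contains exactly one. There are $J-q$ branching creations, and each lies on the path from a top particle to a cherry.

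Suppose there are at most $\delta_1m$ cherries. The branching creations are then covered by at most $\delta_1m$ disjoint chains, in which each creation is attached to one of the two particles of the preceding one. The number $k$ of creations in these chains, first elements excluded, is at least $\alpha m/2$.

There are at most $3^m(\delta_1m)^k$ ways to choose the chains. The parents comply with probability at most $\prod(2/j)\le2^k/k!$. Since (4.3) holds for fixed parents, this set has
$$\mathbf P\le w\,C^m(4e\delta_1/\alpha)^{\alpha m/2},$$
which suffices for $\delta_1$ small.

So we may assume that there are more than $\delta_1m$ cherries. Their sides are disjoint, and each side contains at most one root at any time. At most $p+Km/\ell^2\le\delta_1m/4$ terminal roots are deleted by an observation or belong to an exceptional layer. If the terminal root of a fresh side is not one of these, it touches another tree. That side then comes in contact with a particle outside it.

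**Step 2: few creations are hurried or crowded.** Put $\tau=\varepsilon^{1-1/4d}$ and $r=10m\tau$. A creation is *hurried* if $[t_j-\tau,t_j)$ contains another creation time or some $\theta_k$. It is *crowded* if its parent has another particle within distance $r$ at time $t_j^+$. If a creation is neither, its two particles have no contact during $[t_j-\tau,t_j)$.

Draw the times independently before ordering them. If $\delta_1m/4$ creations are hurried, then at least $\delta_1m/8$ times fall within $\tau$ of a time drawn earlier or of some $\theta_k$. This has probability at most $2^m(Cm\tau)^{\delta_1m/8}$, which gives (4.5).

Let $D_j$ be the number of particles having a neighbor within distance $r$ at time $t_j^+$. Suppose that $D_j\le\delta_2m$ for all $j$. Given the earlier variables, creation $j$ is crowded with probability at most $\delta_2m/j$. Hence $\delta_1m/4$ crowded creations have probability at most
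$$2^m(4e\delta_2/\delta_1)^{\delta_1m/4}.$$

For connected histories, we also need the factor $w$. Declare that two groups also merge when two of their particles are within distance $r$ at a creation time. This does not affect (4.3), because $r^d\le\varepsilon^{d-1}$. Whether creation $j$ is crowded now depends only on the translations of earlier merges. Parents and translations can then be integrated together in reverse order, and both gains are obtained. This suffices for $\delta_2$ small.

**Step 3: there are few close pairs.** We prove (4.5) for the set where $D_j>\delta_2m$ for some $j$. At a cost $m^{Cm}$, fix $j$, $t=t_j$, $\mathsf D$, the parents, the signs of the $b_i$ and the layers of the creations. Bound $|b_i|$ by $2m$ for $i\ge j$. By the Cauchy–Schwarz inequality, it suffices to estimate
$$I=\int\mathbf 1_{D_j>\delta_2m}\,dZ^*\prod_{i<j}b_i^2\,dt_i\,d\omega_i\,dv_i .$$

Let the particles deleted before time $t$ continue freely down to $t$. Let $Z$ be the configuration at time $t$ of all particles introduced so far. By (F2),
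$$I=\mu^{j-1}\int dZ\sum_{\text{preimages of }Z}\ \prod_{i<j}|b_i| .$$
A preimage is recovered by running the dynamics forward from $Z$, with the prescribed interactions. The only freedom is the collision with $a_i$ at which particle $i$ disappears.

We encode this choice by a threshold $\lambda_i\ge0$. In the layer of its creation, particle $i$ disappears as soon as the sum of the normal speeds of its collisions with $a_i$ exceeds $\lambda_i$. Each preimage corresponds to a box of thresholds of volume $\prod|b_i|$, and different preimages give disjoint boxes. By Lemma 1(c), applied between successive creation and layer times, these boxes lie in $[0,m^C]^{j-1}$.

For fixed thresholds, the forward dynamics is deterministic, and groups of particles evolve independently until they meet. At time $t$, the close pairs contain a forest with $k=\lceil\delta_2m/2\rceil$ edges. Their relative positions have volume at most $(Cr^d)^k$.

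Each family is eventually linked by its creations. Hence at least $j-1-k$ further merges occur, and each restricts a relative translation to a volume $m^C\varepsilon^{d-1}$, as in (4.3). Summing over the forests and the orders of the merges gives
$$I\le m^{Cm}(\mu r^d)^k\le m^{Cm}\varepsilon^{3\delta_2m/8}.$$

**Step 4: each cherry gives a small factor.** In the remaining histories, there is a set $\mathcal C$ of at least $\delta_1m/4$ cherries that are neither hurried nor crowded, and whose fresh side has a contact with the outside. At a cost $m^{Cm}$, fix $\mathsf D$, the parents, $\mathcal C$ and the signs of its $b_j$, and use Lebesgue measure for the other parameters.

For every creation, replace $v_j$ by $u_j=v_j-v_{a_j}(t_j^+)$. This change of variables is triangular, has Jacobian one, and gives $|u_j|\le2m$. Fix all parameters except $(\omega_j,u_j)$ for $j\in\mathcal C$.

The *unit* of $j\in\mathcal C$ is its fresh side if $b_j<0$, and both its sides if $b_j>0$. Its *first contact* is the first contact between one of these sides and a particle outside that side. This happens at least $\tau$ after $t_j$. Until then, each side of the unit is a fixed trajectory, translated and boosted according to the state of its first particle.

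List the units as follows. Among those not yet listed, take the one whose first contact comes first. If the other particle of that contact belongs to an unlisted unit, list that unit with it. We obtain disjoint blocks $G_1,G_2,\dots$ of one or two units, and there are at least $\delta_1m/8$ blocks. Fix the list and the pairs of particles involved, again at a cost $m^{Cm}$.

Before the contact of $G_i$, no unit of $G_i,G_{i+1},\dots$ has had a contact. All other particles have therefore moved as if these units were absent. Their trajectories, and the states of the parents from which the units of $G_i$ start, depend only on the parameters of $G_1,\dots,G_{i-1}$.

Let $j$ be the first unit of $G_i$, and fix the parameters of the second one, if any. At time $t_j-\sigma$, the relative position of the two particles of the contact is
$$x(\sigma)-\sigma\xi+O(\varepsilon).$$
Here $x$ does not depend on $(\omega_j,u_j)$ and is $4m$-Lipschitz up to the contact, while $\pm\xi$ is one of the vectors (3.5). The last of these vectors occurs when the two sides of the unit meet each other.

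The contact requires this position to be $O(m\varepsilon)$ for some $\sigma\ge\tau$. By Lemma 1(a,b), this confines $(\omega_j,u_j)$ to a set of measure at most
$$m^C(\varepsilon/\tau)^{(d-1)/d}\le m^C\varepsilon^c .$$
Integrating the blocks from last to first gives $\mathbf M\le m^{Cm}\varepsilon^{c\delta_1m}$, which implies (4.5). ∎

Choose $\alpha$ so that $C^\alpha\le3/2$ in Lemma 2(i). Combining that lemma for $J\le\alpha m$ with Proposition 1, we obtain
$$\mathbf M(\text{histories with }m\text{ creations})\le w\,2^{-m}\qquad\text{for }C_1p\log(2p)\le m\le\varepsilon^{-a}.\tag{4.6}$$

### 4.5 Remainders

**Proposition 2.** *For every $I\subset\{1,\dots,p\}$, the moment $\mathbb E_\varepsilon\prod_{i\in I}Y_i$ equals the sum of its histories without exceptional layers, up to an error at most $e^{-\ell^2/4}$.*

*Proof.* Call a configuration at time $\theta_k$ *bad* if some of its particles are the leaves of an admissible pseudo-trajectory on $[\theta_k,\theta_{k+1}]$ with one root and between $L_k$ and $2L_k$ creations. Denote this event by $\mathcal B_k$.

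We first show that if a pseudo-trajectory in (3.3) has a tree with more than $L_k$ creations, then its leaves form a bad configuration. Define the *past* of a particle at time $t$ by following it backward and adding every particle that is created on, or collides with, a particle already included. A past is itself an admissible pseudo-trajectory with one root, each added collision being a creation with $b>0$. Its root can be extended freely up to $\theta_{k+1}$.

Pasts have size one at time $\theta_k$. As time increases, their maximal size at most doubles at each interaction. The past of a root at $\theta_{k+1}$ contains its tree, so some past has size in $(L_k,2L_k]$. This proves the claim.

Split the correlation functions as $F=F^g+F^b$, corresponding to the weights $W\mathbf 1_{\mathcal B_k^c}$ and $W\mathbf 1_{\mathcal B_k}$. By the claim, the remainder in the layer rule is the sum of two parts:

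- **(A)** the terms of (3.3) for $F^g$ in which all trees have at most $L_k$ creations and one has more than $M_k$;
- **(B)** the function $F^b(\theta_{k+1})$, minus the truncated series applied to $F^b(\theta_k)$.

In (A), bound $|F^g|$ by $(C\varepsilon^{-d})^p$ times the correlation function for $W=1$. Recenter the latter by (4.1) and continue the expansion in absolute value. This produces histories with an exceptional layer, and further terms of type (B). These histories have $m\ge\ell^2$, so by (4.6) they contribute at most $e^{-\ell^2/2}$.

For (B), use the norms $|G|_{(l)}=\int|G|(1+|V_n|^2)^l\,dZ_n$. By (F2), (F3) and Lemma 4, one application of a rule involving at most $N$ particles maps $|\cdot|_{(l+N)}$ to $|\cdot|_{(l)}$ with norm at most $\exp(C(N^4+l^2)|\log\varepsilon|)$.

A term (B) in layer $k$ and the rules preceding it involve at most $M_k^2$ particles. We have $\mathcal N\le C\varepsilon^{-d}$, and the total energy has an exponential moment bounded by $e^{C\varepsilon^{-d}}$. The Cauchy–Schwarz inequality therefore bounds the total contribution of these terms by
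$$\exp(M_k^{10})\,\mathbb P_\varepsilon(\mathcal B_k)^{1/2}.\tag{4.7}$$

It remains to prove that $\mathbb P_\varepsilon(\mathcal B_k)\le e^{-L_k/2}$, which we do by induction on $k$, starting at $k=0$. The probability is at most the expected number of tuples that make the configuration bad. By (F2), this is at most $\mu$ times the integral over the root of the terms of (3.3) with $n=1$ and $L_k\le m\le2L_k$, taken in absolute value.

These terms form an exceptional layer. Expand below it as for (A). The terms of type (B) now concern only layers $k'<k$, so (4.6), (4.7) and the induction hypothesis give
$$\mathbb P_\varepsilon(\mathcal B_k)\le\mu\sum_{m\ge L_k}2^{-m}+\mu\sum_{k'<k}e^{-L_{k'}/5}\le e^{-L_k/2}.$$
Thus (4.7) is at most $e^{-L_k/5}$, and the proposition follows. ∎

### 4.6 Cumulants and clusters

*Proof of Theorem 1.* Take $p$ independent replicas of the gas and put $\vartheta=e^{2\pi\mathrm i/p}$. Good's formula [10] reads
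$$\kappa_p(Y_1,\dots,Y_p)=\frac1p\,\mathbb E\prod_{i=1}^p\sum_{r=1}^p\vartheta^rY_i^{(r)} .\tag{4.8}$$
It holds because the joint cumulant of any $k<p$ of these factors contains $\sum_r\vartheta^{rk}=0$.

Expand the product and apply Proposition 2 in each replica. Up to an error $O(1)$, we obtain a sum over superposed histories. Link two families when their trees touch, whatever their replicas, and attach each observation to the family on which it acts.

Suppose the component of the first observation contains $k<p$ observations. Shift its replica indices cyclically and leave the rest unchanged. This preserves trajectories, constraints and weights, except for a factor $\vartheta^k$. The sum over the $p$ shifts therefore vanishes. Only histories with a single component remain, and these are connected.

Histories with $q$ families carry a factor $\mu^q$, and here $w=\mu^{1-q}$. We use (4.6) for $m\ge C_1p\log(2p)$ and Lemma 2(i) for smaller $m$. This gives
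$$|\kappa_p(Y_1,\dots,Y_p)|\le Cp\,\mu\Big(1+\sum_{m<C_1p\log(2p)}\Gamma\,C^{m+p}\Big)\le C^p(p!)^\gamma\mu .$$
Dividing by $\mu^{p/2}$ proves the theorem for $p\le\varepsilon^{-a_0}$.

For larger $p$, apply (4.8) to $\pi^\varepsilon_{s_i}(h_i)$. It bounds the cumulant of the fluctuation field by $(Cp\,\varepsilon^{-d})^p$. Since $\varepsilon^{-1}\le p^{1/a_0}$, the result follows after increasing $\gamma$. ∎

## 5 The fluctuating Boltzmann equation

Write
$$d\mathsf m=\delta(x_1-x_2)\,((v_1-v_2)\cdot\omega)_+\,d\omega\,dz_1\,dz_2,\qquad\Delta\varphi=\varphi(z_1')+\varphi(z_2')-\varphi(z_1)-\varphi(z_2).$$
The noise in (1.1) is white in time, with covariance
$$\mathbf{Cov}_t(\varphi,\psi)=\frac12\int f_t(z_1)f_t(z_2)\,\Delta\varphi\,\Delta\psi\,d\mathsf m .$$
The initial field is an independent white noise of intensity $f^0$. As in [3], the solution of (1.1) is the centered Gaussian process such that, for $s_1\ge s_2$,
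$$\mathbb E\,\zeta_{s_1}(h_1)\zeta_{s_2}(h_2)=\int f^0\varphi_0\psi_0+\int_0^{s_2}\mathbf{Cov}_t(\varphi_t,\psi_t)\,dt,\tag{5.1}$$
where $\varphi_t=U^*(s_1,t)h_1$ and $\psi_t=U^*(s_2,t)h_2$. Let $\mathcal S$ be the space of smooth functions on $\mathbb D$ whose derivatives all decay rapidly in $v$.

**Theorem 2 (Fluctuating Boltzmann equation).** *Let $d\ge2$ and assume (H). Then $\zeta^\varepsilon$ converges in law in $D([0,T],\mathcal S')$ to the solution $\zeta$ of (1.1). If $h_1,h_2$ are bounded and Lipschitz in $x$, then, uniformly in $s_1,s_2\in[0,T]$,*
$$\mathbb E_\varepsilon\,\zeta^\varepsilon_{s_1}(h_1)\zeta^\varepsilon_{s_2}(h_2)=\mathbb E\,\zeta_{s_1}(h_1)\zeta_{s_2}(h_2)+O(\varepsilon^c).\tag{5.2}$$

*Proof.* **Covariance.** Take $p=2$ in Section 4.6. By (4.6), histories with $m\ge\delta|\log\varepsilon|$ contribute $O(\varepsilon^c)$ to $\mu^{-1}\kappa_2(Y_1,Y_2)$. For $\delta$ small, so do the remaining histories that are not simple, by Lemma 3. A terminal root must be deleted by an observation or touch a tree of its own replica. This leaves two kinds of simple histories, both within a single replica.

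- If $q=1$, there is one marked leaf in each layer from $s_1$ to $s_2$, and the second observation deletes the last one.
- If $q=2$, each family has one marked leaf per layer until the layer of the contact, where both trees are terminal. If both are real, the two particles collide. In the three other cases they cross, with total sign $-1-1+1=-1$.

Parametrize the contact by (4.4). At a cost $O(\varepsilon^c)$, we can replace $g_k$ by $f(\theta_k)$, by Lemma 4. We can remove the shifts of size $\varepsilon$, by (3.2) and the regularity of the $h_i$. We can also integrate over all parameters and all $m$, ignoring other contacts, by Lemma 3 and Lemma 2(i) with $J\le2$.

What remains is a sum of Boltzmann trees. The subtrees following the contact, at time $t$, sum to $f_t$. Trees with one distinguished leaf, the others being evaluated by $f$, sum to the derivative of the Boltzmann series with respect to its datum, which is $U$. The limit is therefore
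$$\int f_{s_2}\varphi_{s_2}\psi_{s_2}+\int_0^{s_2}\mathcal R_t\,dt,\qquad\mathcal R_t=\int\varphi_t(z_1)\psi_t(z_2)\big[f_t(z_1')f_t(z_2')-f_t(z_1)f_t(z_2)\big]\,d\mathsf m,$$
as in [20].

To identify it, put $\Phi=\varphi_t(z_1)+\varphi_t(z_2)$ and $\Psi=\psi_t(z_1)+\psi_t(z_2)$, and use primes for the values after scattering. The equations for $f,\varphi,\psi$ and the symmetries of $d\mathsf m$ give
$$\frac d{dt}\int f_t\varphi_t\psi_t+\mathcal R_t=\frac12\int f_t(z_1)f_t(z_2)\big[\Phi'\Psi'-\Phi\Psi-\Psi\Delta\varphi_t-\Phi\Delta\psi_t\big]\,d\mathsf m .$$
The bracket equals $\Delta\varphi_t\,\Delta\psi_t$. Integrating in time gives (5.1), and (5.2) follows.

By Theorem 1, all cumulants of order at least three vanish in the limit. The finite-dimensional distributions thus converge.

**Tightness.** By Mitoma's theorem [13], it suffices to prove tightness of $X_t=\zeta^\varepsilon_t(h)$ for each $h\in\mathcal S$. Since $|U^*(t,s)h-h|\le C_h|t-s|e^{\beta|v|^2/2}$, formula (5.1) gives $\mathbb E|\zeta_t(h)-\zeta_s(h)|^2\le C_h|t-s|$. Expressing moments through cumulants, (5.2) and Theorem 1 yield, for some $c>0$ and every $k$,
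$$\mathbb E_\varepsilon|X_t-X_s|^{2k}\le C_{k,h}\big(|t-s|+\varepsilon^c\big)^k .\tag{5.3}$$

By Kolmogorov's criterion, the linear interpolation of $X$ on a grid of mesh $\varepsilon^c$ is tight in $C([0,T])$. Consider a finer grid, of mesh $\tau=\varepsilon^{6d}$. For $k$ large, (5.3) and a union bound show that the maximal difference between $X$ and its interpolation on this grid tends to zero in probability. It remains to control $X$ inside the fine cells.

Outside an event of exponentially small probability, the total energy is at most $\varepsilon^{-2d}$. A particle that collides during a cell is then, at the start $t$ of that cell, within distance $\varepsilon+2\tau\varepsilon^{-d}$ of another particle. Each particle has a bounded number of such neighbors. Hence only a bounded number of particles collide in the cell, unless there are two disjoint pairs of this kind.

To bound the probability of two such pairs, expand $F_4(t)$, for $W=1$, by the rules of Section 4.1, with at most four top particles. Split the result as $F_4\le F'+F''$, where $F'$ collects the histories with $m\le\delta|\log\varepsilon|$ or $J\le\alpha m$. For $\delta,\alpha$ small, Lemma 2(i) with fixed positions gives
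$$\sup_{X_4}\int F'\,dV_4\le\varepsilon^{-1}.$$
Proposition 1 and the proof of Proposition 2 show that $\|F''\|_{L^1}$ is smaller than any power of $\varepsilon$.

Each pair has its relative position in a shell of volume $C\tau/\varepsilon$. The probability of two disjoint pairs in some cell is therefore at most
$$C\tau^{-1}\mu^4\varepsilon^{-1}(\tau/\varepsilon)^2\le C\varepsilon^{2d}.$$
Outside these events, $\sum_ih(\mathbf z_i(t))$ oscillates by $O(1+\tau\mathcal N)=O(1)$ in every cell. The same holds for its expectation, because $\mathcal N\le C\varepsilon^{-d}$. Thus $X$ oscillates by $O(\mu^{-1/2})$ in each cell, which proves tightness. ∎

## 6 Moderate deviations

Since Theorem 1 holds at all orders, it also controls events of very small probability. Let $G$ be a standard Gaussian variable.

**Theorem 3 (Gaussian tails).** *Assume (H). Let $X^\varepsilon=\sum_{i=1}^{n_0}\zeta^\varepsilon_{s_i}(h_i)$, where $s_i\in[0,T]$ and the $h_i$ are bounded and Lipschitz in $x$. Suppose that the limiting variance $\Sigma^2$, given by (5.1), is positive. Then there is $c>0$ such that, uniformly for $0\le x\le\varepsilon^{-c}$,*
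$$\mathbb P_\varepsilon(\pm X^\varepsilon\ge\Sigma x)=\mathbb P(G\ge x)\,\big(1+O(\varepsilon^c)\big).$$

*Proof.* We use the following result from [17, Chapter 2]; see also [8]. Let $X$ be centered with variance one, and suppose that $|\kappa_p(X)|\le(p!)^{1+\gamma}\Delta^{2-p}$ for all $p\ge3$. Put $\Delta_\gamma=\Delta^{1/(1+2\gamma)}$. Then, for $\Delta$ large and $0\le x\le c_\gamma\Delta_\gamma^{1/3}$,
$$\Big|\log\frac{\mathbb P(X\ge x)}{\mathbb P(G\ge x)}\Big|\le C_\gamma\,\frac{1+x^3}{\Delta_\gamma}.$$

Let $\Sigma_\varepsilon^2$ be the variance of $X^\varepsilon$. By Theorem 1 and multilinearity, $\pm X^\varepsilon/\Sigma_\varepsilon$ satisfies the hypothesis with $\Delta=c\sqrt\mu$. By (5.2), $\Sigma_\varepsilon/\Sigma=1+O(\varepsilon^{c_0})$ for some $c_0>0$. Replacing $\Sigma_\varepsilon$ by $\Sigma$ changes the logarithm of the Gaussian tail by $O((1+x^2)\varepsilon^{c_0})$. The theorem follows for $c$ small enough. ∎
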